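# Beurling's density theorem for all totally positive functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all semi-regular Gabor frames $\mathcal G(g,\Lambda\times\beta\mathbb Z)$ for every continuous integrable totally positive window $g$. For windows of infinite order the criterion is $D^-(\Lambda)>\beta$. For windows of finite order, one explicit gap condition must be added. We also prove Beurling's sampling theorem for arbitrary separated translates of any totally positive function of infinite order, and show that this theorem characterizes such functions. The main tool is a local variation-diminishing inequality for infinite sums of translates. Finally, we find the sharp density for the transposed Poisson kernel problem of Belov and Semenov, and we characterize hyperbolic secant Gabor frames on products of two arbitrary separated sets.

## 1. Introduction

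### Setting

In this paper a *totally positive (TP) function* is a continuous integrable $g\not\equiv0$ such that $\det(g(x_i-y_j))\ge0$ whenever $x_1<\dots<x_r$ and $y_1<\dots<y_r$. By Schoenberg's theorem [S], up to translations and positive factors these are exactly the continuous probability densities with

$$\int g(x)e^{-\zeta x}\,dx=e^{\gamma\zeta^2}\prod_j\frac{e^{\nu_j\zeta}}{1+\nu_j\zeta}\qquad\Big(|\operatorname{Re}\zeta|\sup_j|\nu_j|<1\Big).\tag{1}$$

Here $\gamma\ge0$, the $\nu_j$ are real and nonzero, $|\nu_1|\ge|\nu_2|\ge\cdots$, and $\sum\nu_j^2<\infty$.

The *order* $N\in\{2,3,\dots,\infty\}$ is the number of factors if $\gamma=0$, and is $\infty$ if $\gamma>0$. When $N<\infty$ we always translate $g$ so that its transform is $\prod_j(1+\nu_j\zeta)^{-1}$.

A set is *$\delta$-separated* if distinct points are at distance at least $\delta>0$. We write $D^\pm$ for the upper and lower Beurling densities, and

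$$\mathcal G(g,\Lambda\times M)=\{e^{2\pi i\mu t}g(t-\lambda):\lambda\in\Lambda,\ \mu\in M\},\qquad A_{X,Y}=\big(g(x-y)\big)_{x\in X,\,y\in Y}.$$

The matrix $A_{X,Y}$ maps $c$ to the samples on $X$ of $f=\sum_{y\in Y}c_y\,g(\cdot-y)$. For separated sets it is bounded on every $\ell^p$, and stable sampling means that it is bounded below.

### Previous results

*Lattices.* De Dios Pont, Gröchenig, Liehr, Shafkulovska and Taylor [DGLST], building on [GS, GRS1, Gr], proved that for every TP function $\mathcal G(g,\alpha\mathbb Z\times\beta\mathbb Z)$ is a frame if and only if $\alpha\beta<1$. They also proved a Kadets-type theorem for $Y=\mathbb Z$. It requires a sample in each of a sequence of consecutive unit intervals, so it does not apply to sets with large gaps.

*Irregular sets, infinite order.* Sharp density theorems were known only for special functions.

- The Gaussian was treated by Lyubarskii and Seip–Wallstén [L, SW].
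- Gröchenig, Romero and Stöckler [GRS1] treated (1) with $\gamma>0$ and *finitely many* factors. They showed that $D^-(X)>1$ implies sampling for $Y=\mathbb Z$, and that $\mathcal G(g,\Lambda\times\mathbb Z)$ is a frame exactly when $D^-(\Lambda)>1$. They left infinite products open.
- Hyperbolic secants were treated in [GRS2, BB], and with irregular $Y$ in [UZ].

For general TP functions, Krishtal and Wu [KW] showed that each separated $Y$ admits *some* $X$ for which $A_{X,Y}$ is invertible.

*Irregular sets, finite order.* Here density alone is not enough. Sufficient conditions are given in [GS]. Exact frame criteria were known for the discontinuous one-sided exponential [BKL] and for $e^{-a|x|}$. The latter is due to Belov and Semenov [BS], who state it for the Fourier transform, the Poisson kernel.

### New results

**Theorem A (Gabor frames).** *Let $g$ be any TP function, of order $N$. Let $\beta>0$, and let $\Lambda=\{\lambda_k\}$ be a separated set listed in increasing order. Then $\mathcal G(g,\Lambda\times\beta\mathbb Z)$ is a frame for $L^2(\mathbb R)$ if and only if*

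$$D^-(\Lambda)>\beta\qquad\text{and}\qquad\sup_{k<l}\big(\beta(\lambda_l-\lambda_k)-(l-k)\big)<N-1.$$

*For $N=\infty$ the second condition follows from the first.*

The case $\Lambda=\alpha\mathbb Z$ is the frame set theorem of [DGLST], which we do not use. The case $g=e^{-a|x|}$, where $N=2$, gives the criterion of [BS] with its two gap conditions replaced by one inequality. Separation is no real restriction. By a standard perturbation argument [BS, §5.2], an arbitrary $\Lambda$ gives a frame exactly when $D^+(\Lambda)<\infty$ and some separated subset gives a frame.

Write $X\succ Y$ if there are $\varepsilon,C>0$ such that

$$\#(X\cap I)\ge\#(Y\cap I)+\varepsilon|I|-C\quad\text{for all compact intervals }I.\tag{2}$$

This holds in particular when $D^-(X)>D^+(Y)$.

**Theorem B (sampling).** *Let $g$ be TP of order $N$, let $X\succ Y$ be $\delta$-separated sets, and let $1\le p\le\infty$.*

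*(a) If $N=\infty$, then $A_{X,Y}$ is bounded below on $\ell^p$.*

*(b) If $N<\infty$, then $A_{X,Y}$ is bounded below on $\ell^p$ if and only if there is $\eta>0$ such that*

$$\#(X\cap[a+\eta,b-\eta])\ge\#(Y\cap[a,b])-N\quad\text{for all }a<b.\tag{3}$$

*The lower bound depends only on $g,\delta,\varepsilon,C$ and, in (b), on $\eta$.*

For $N=\infty$ it follows that $\|f|_X\|_{\ell^p}\asymp\|c\|_p\asymp\|f\|_{L^p}$. To get the last equivalence, apply (a) to the sets $t+\frac\delta2\mathbb Z$ and integrate in $t$. By duality, $A_{X,Y}$ is onto when $Y\succ X$.

So in the shift-invariant space of *any* TP function of infinite order, separated sets with $D^->1$ are sampling and those with $D^+<1$ are interpolating. New cases include $e^{x-e^x}$, $x/\sinh x$, and $(\cosh x)^{-a}$ for $a>0$, $a\ne1$.

Total positivity is also necessary.

**Theorem C (converse).** *Let $g$ be real and continuous, with $\sum_k\max_{[k,k+1]}|g|<\infty$. The following are equivalent.*

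*(i) $A_{X,Y}$ is bounded below on $\ell^2$ for all separated sets with $D^-(X)>D^+(Y)$.*

*(ii) One of $\pm g$ is TP of infinite order.*

The core of the paper is a uniqueness theorem that needs no density gap.

**Theorem D (uniqueness).** *Let $g$ be TP of infinite order, and let $X,Y$ be separated. Suppose that $\#(X\cap I)-\#(Y\cap I)\to\infty$ as $R\to\infty$, both for $I=[0,R]$ and for $I=[-R,0]$. Then $A_{X,Y}$ is injective on $\ell^\infty(Y)$.*

Belov and Semenov ask what happens for the Poisson kernel when the regular and irregular factors are exchanged. We show that the sharp sufficient density doubles. For hyperbolic secants, in contrast, both factors may be irregular.

**Theorem E.** *Let $\Lambda,M$ denote separated sets.*

*(a) Let $g(x)=(x^2+w^2)^{-1}$ with $w>0$, and let $\beta>0$. Then $\mathcal G(g,\Lambda\times\beta\mathbb Z)$ is a frame whenever $D^-(\Lambda)>2\beta$. It fails to be a frame for some $\Lambda$ with $D^-(\Lambda)=D^+(\Lambda)=2\beta$.*

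*(b) Let $g(x)=(e^{ax}+e^{-bx})^{-1}$ with $a,b>0$. Then $\mathcal G(g,\Lambda\times M)$ is a frame if and only if $D^-(\Lambda)D^-(M)>1$.*

Part (b) was known when one factor is a lattice [GRS2, BB]. Sufficient conditions for two irregular factors are given in [Ga]. Part (a) does not classify the individual sets of density between $\beta$ and $2\beta$, and Theorem B does not address critical density.

### Method

For a strictly totally positive kernel, a nontrivial combination of $r$ translates has fewer than $r$ zeros. The difficulty with an infinite sum is that its tails might create extra zeros. We cut the sum at two coefficients that dominate their respective tails, and treat each tail as a single function. A monotonicity property of minors shows that the resulting $r\times r$ determinant is dominated by one term, uniformly in $r$. The required estimate then has to be checked on just one explicit configuration.

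The use of Rolle's theorem to remove finitely many factors of (1) comes from [GRS1]. The passage from uniqueness to stability is Beurling's weak-limit method.

## 2. Standard facts

Let $D=d/dx$, let $\check g(x)=g(-x)$, and let $\varphi_\tau$ be the centered Gaussian density of variance $2\tau$. We normalize TP functions to have integral $1$.

**(F1)** TP functions are log-concave and decay exponentially [S]. Applying $1+\nu_jD$ deletes the denominator $1+\nu_j\zeta$ in (1). Hence $g$ is Lipschitz and $g'$ decays exponentially. If $N=\infty$, deleting finitely many denominators gives a smooth TP probability density. In particular,

$$g_n:=\prod_{j\le n}(1+\nu_jD)\,g$$

is such a density, with variance $2\gamma+\sum_{j>n}\nu_j^2$.

**(F2)** If $\gamma>0$, then $g$ is *strictly* TP: all the determinants $\det(g(x_i-y_j))$ are positive [SWh].

**(F3)** If $h\not\equiv0$ is real, bounded and continuous, then the number of distinct real zeros of $h*\varphi_\tau$ is at most the number of sign changes of $h$ [K, Ch. 5].

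**(F4)** If $g$ is in Feichtinger's algebra and $\mathcal G(g,\Lambda\times M)$ is a frame, then $D^-(\Lambda)D^-(M)>1$ [AFK, Theorem 1.5]. This applies to TP functions, because $g$ and $g'$ decay exponentially.

We use Rolle's theorem through the identity

$$(1+\nu D)h=\nu e^{-x/\nu}\big(e^{x/\nu}h\big)'.\tag{4}$$

## 3. A local variation-diminishing inequality

For finite sets $\mathbf x,\mathbf y$ of equal size, listed in increasing order, put $[\mathbf x;\mathbf y]=\det(g(x_i-y_j))$. The first lemma follows from two classical determinant identities.

**Lemma 1.** *Let $g$ be strictly TP, $r\ge2$ and $w<w'$. For $x_1<\dots<x_r$ and $z_1<\dots<z_{r-1}<w$, put*

$$\rho(\mathbf x,\mathbf z)=\frac{[\mathbf x;\mathbf z,w']}{[\mathbf x;\mathbf z,w]}.$$

*If two such configurations satisfy $\mathbf x\le\mathbf x^*$ and $\mathbf z\le\mathbf z^*$ coordinatewise, then $\rho(\mathbf x,\mathbf z)\le\rho(\mathbf x^*,\mathbf z^*)$.*

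*Proof.* Raise the coordinates one at a time, starting from the last. This reduces the claim to the case where exactly one coordinate changes. If it belongs to $\mathbf x$, the Desnanot–Jacobi identity gives

$$[\mathbf x;\mathbf z,w]\,[\mathbf x^*;\mathbf z,w']-[\mathbf x;\mathbf z,w']\,[\mathbf x^*;\mathbf z,w]=[\mathbf x\cap\mathbf x^*;\mathbf z]\,[\mathbf x\cup\mathbf x^*;\mathbf z,w,w']>0.$$

If it belongs to $\mathbf z$, the three-term Plücker relation gives

$$[\mathbf x;\mathbf z,w]\,[\mathbf x;\mathbf z^*,w']-[\mathbf x;\mathbf z,w']\,[\mathbf x;\mathbf z^*,w]=[\mathbf x;\mathbf z\cup\mathbf z^*]\,[\mathbf x;\mathbf z\cap\mathbf z^*,w,w']>0.\qquad\square$$

**Definition.** A function $g$ is *$(\delta,T)$-admissible* if the following holds for each $h\in\{g,\check g\}$, each $s\in[\delta/2,\delta]$ and each $r\ge2$. There are real numbers $b_0=1,b_1,\dots,b_r$ with $|b_1|\le1/7$ such that

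$$U(x)=\sum_{i=0}^r b_i\,h(x+is)\tag{5}$$

has zeros $\xi_1>\dots>\xi_r$ with $\xi_m\ge-T-ms$.

Multiplying $g$ by a nonzero constant preserves this property. Translating $g$ by $t$ preserves it with $T+|t|$ in place of $T$.

**Proposition 2.** *Let $g$ be strictly TP and $(\delta,T)$-admissible. Let $Y$ be $\delta$-separated, $c\in\ell^\infty(Y)$, and $f=\sum c_y\,g(\cdot-y)$. Suppose that the points $u<v$ of $Y$ satisfy*

$$|c_y|\le2|c_u|\quad(y<u),\qquad|c_y|\le2|c_v|\quad(y>v),\tag{6}$$

*and put $r=\#(Y\cap[u,v])$. If $f$ vanishes at points $x_1<\dots<x_r$ with*

$$x_m\ge u+T+m\delta,\qquad x_{r+1-m}\le v-T-m\delta\qquad(1\le m\le r),\tag{7}$$

*then $c=0$.*

*Proof.* Let $\mathbf z$ be an increasing $(r-1)$-tuple with $z_{r-m}\le v-m\delta$ for $1\le m<r$. We claim that

$$[\mathbf x;\mathbf z,w+s]\le\tfrac17\,[\mathbf x;\mathbf z,w]\qquad(w\ge v,\ \ \delta/2\le s\le\delta).\tag{8}$$

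Take $U$ as in (5) with $h=g$, and put

$$x^*_{r+1-m}=w+s+\xi_m,\qquad z^*_{r-m}=w-ms.$$

Then $\mathbf x\le\mathbf x^*$ by (7), and $\mathbf z\le\mathbf z^*$. The function

$$U(x-w-s)=g(x-w-s)+b_1\,g(x-w)+\sum_{m=1}^{r-1}b_{m+1}\,g(x-z^*_{r-m})$$

vanishes on $\mathbf x^*$. Using its values as the last column of a determinant gives

$$[\mathbf x^*;\mathbf z^*,w+s]+b_1[\mathbf x^*;\mathbf z^*,w]=0.$$

So $\rho(\mathbf x^*,\mathbf z^*)=-b_1\le1/7$, and Lemma 1 yields (8).

Let $u=u_0>u_1>\cdots$ and $v=v_0<v_1<\cdots$ be the points of $Y$ outside $(u,v)$. Either list may be finite. Let $\mathbf y=Y\cap(u,v)$ and

$$\Delta_{ij}=[\mathbf x;u_i,\mathbf y,v_j]>0.$$

Each gap $v_{j+1}-v_j\ge\delta$ is a sum of one or more numbers in $[\delta/2,\delta]$. Hence (8), with $\mathbf z=(u_i,\mathbf y)$, gives $\Delta_{i,j+1}\le\Delta_{ij}/7$. The reflected argument, using $\check g$ and the first inequality in (7), gives $\Delta_{i+1,j}\le\Delta_{ij}/7$. Therefore $\Delta_{ij}\le7^{-i-j}\Delta_{00}$.

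By (6) we can write $c_{u_i}=\alpha_ic_u$ and $c_{v_j}=\alpha'_jc_v$, with $\alpha_0=\alpha_0'=1$ and $|\alpha_i|,|\alpha'_j|\le2$. Then $f$ is the combination, with coefficients $(c_y)_{u\le y\le v}$, of the $r$ functions

$$\sum_i\alpha_i\,g(\cdot-u_i),\qquad g(\cdot-y)\quad(y\in\mathbf y),\qquad\sum_j\alpha'_j\,g(\cdot-v_j).$$

The determinant of their values on $\mathbf x$ is $\sum_{i,j}\alpha_i\alpha_j'\Delta_{ij}$. It differs from $\Delta_{00}$ by at most

$$\Big(\big(1+2\textstyle\sum_{i\ge1}7^{-i}\big)^2-1\Big)\Delta_{00}=\tfrac79\Delta_{00},$$

so it is nonzero. Thus $c_y=0$ for $u\le y\le v$, and (6) gives $c=0$. $\square$

Every TP function of infinite order becomes admissible after finitely many factors are removed.

**Lemma 3.** *Let $g$ be TP of infinite order and let $\delta>0$. There are $n$ and $T$ such that:*

*(a) if $\gamma=0$, then $n\ge1$ and $g_n*\varphi_\tau$ is $(\delta,T)$-admissible for all small $\tau>0$;*

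*(b) if $\gamma>0$, then $g_n$ is $(\delta,T)$-admissible.*

*Proof.* (a) Fix $n\ge1$ so large that, for small $\tau$, the log-concave density $g_n*\varphi_\tau$ has standard deviation $\sigma\le\delta/300$. These densities converge uniformly to $g_n$ as $\tau\to0$, so their maximum points stay bounded. It therefore suffices to show that a log-concave density $h$ with $\sigma\le\delta/300$ and maximum at $0$ is $(\delta,0)$-admissible. This class is invariant under reflection.

By Chebyshev's inequality, an interval of length $4\sigma$ carries mass at least $3/4$. So $h(0)\ge3/(16\sigma)$. Monotonicity on each side of $0$ gives

$$h(\pm s)\le1/s\le2/\delta\le h(0)/28.$$

By log-concavity, $h(ks)\le28^{-|k|}h(0)$ for all $k\in\mathbb Z$. Take $b_i=(-1/7)^i$. For $0\le m\le r$,

$$(-7)^mU(-ms)=\sum_{i=0}^r(-7)^{m-i}h\big((i-m)s\big)\ge h(0)\Big(1-2\sum_{k\ge1}4^{-k}\Big)>0.$$

Hence $U$ has a zero in each interval $(-ms,-(m-1)s)$, $1\le m\le r$.

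(b) Put $a=1/(4\gamma)$ and $G(x)=e^{-ax^2}$. We first construct $U$ for $G$. Put

$$q=e^{-2as^2}\le q_0=e^{-a\delta^2/2},\qquad Q=\prod_{j\ge1}(1-q_0^j)^{-1}.$$

The Gaussian binomial coefficients satisfy $0<\binom ri_q\le Q$. Fix $T>0$ with $Qe^{-a\delta T}\le1/7$, and set

$$b_i=(-1)^ie^{-2asTi}\binom ri_q.$$

Then $b_0=1$ and $|b_1|\le1/7$. By the $q$-binomial theorem,

$$U_0(x):=\sum_{i=0}^rb_i\,G(x+is)=G(x)\prod_{j=1}^r\Big(1-q^{j-1/2}e^{-2as(x+T)}\Big).$$

Let $t_m=-T-ms$ for $0\le m\le r$. At $t_m$ the factors are $1-q^{j-m-1/2}$, and $G(t_m)=e^{-aT^2}e^{-2asTm}q^{m^2/2}$. Extracting $-q^{j-m-1/2}$ from each factor with $j\le m$, we get

$$(-1)^mU_0(t_m)\ge c_0\,e^{-2asTm},\qquad c_0=e^{-aT^2}\prod_{j\ge1}\big(1-q_0^{j-1/2}\big)^2>0.\tag{9}$$

This sign pattern is stable under perturbation. Put $K=2aT+1$, and suppose that

$$|h(x)-G(x)|\le\theta e^{-K|x|}\qquad(x\in\mathbb R).\tag{10}$$

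With the same $b_i$, the function $U$ in (5) satisfies

$$|U(t_m)-U_0(t_m)|\le\theta Qe^{KT}\sum_ie^{-2asTi}e^{-Ks|i-m|}\le\theta Qe^{KT}e^{-2asTm}\sum_{k\in\mathbb Z}e^{-\delta|k|/2}.$$

If $\theta$ is small enough, independently of $r$ and $s$, then (9) shows that $U$ alternates in sign on $t_0,\dots,t_r$. Since (10) is invariant under reflection, $h$ is $(\delta,T)$-admissible.

It remains to arrange (10). Up to a translation and a constant factor, $g_n=G*\kappa_n$, where $\kappa_n$ is a probability measure with mean $0$ and variance $\sigma_n^2=\sum_{j>n}\nu_j^2$. If the product in (1) is finite, remove all its factors, so that $G*\kappa_n=G$.

Otherwise $\sigma_n\to0$, and (1) gives $\int e^{\zeta t}d\kappa_n(t)\le e^{\zeta^2\sigma_n^2}$ for real $\zeta$ with $|\zeta|\sigma_n\le\frac12$. We have

$$|G(x-t)-G(x)|\le C_K|t|e^{K|t|}e^{-K|x|},$$

and $\int|t|e^{K|t|}d\kappa_n(t)\to0$ by the Cauchy–Schwarz inequality. So $G*\kappa_n$ satisfies (10) for large $n$. Fix such an $n$ and enlarge $T$ to absorb the translation. $\square$

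## 4. Uniqueness

For $f=\sum c_y\,g(\cdot-y)$ with $c$ bounded, write

$$f_n=\prod_{j\le n}(1+\nu_jD)f=\sum_yc_y\,g_n(\cdot-y).$$

When $\gamma=0$, the function $f$ can vanish on whole intervals. The next lemma controls this.

**Lemma 4.** *Suppose that $\gamma=0$ and infinitely many $\nu_j$ are positive. Let $Y$ be $\delta$-separated and $0\ne c\in\ell^\infty(Y)$. Then there is $x_0$ such that $f$ vanishes identically on no open subinterval of $(x_0,\infty)$.*

*Proof. Case 1: $\sum|\nu_j|=\infty$.* Since $\nu_jD=(1+\nu_jD)-1$, the function $\nu_1\cdots\nu_n\,g^{(n)}$ is a signed sum of $2^n$ probability densities. So $\|g^{(n)}\|_1\le2^n/|\nu_1\cdots\nu_n|$. The inequality $\sum_y|h(x-y)|\le\delta^{-1}\|h\|_1+\|h'\|_1$ then gives

$$\|f^{(n)}\|_\infty\le C\,2^nM_n,\qquad M_n=|\nu_1\cdots\nu_{n+1}|^{-1}.$$

The sequence $M_n$ is log-convex and $\sum M_{n-1}/M_n=\infty$. By the Denjoy–Carleman theorem [R, Theorem 19.11], $f$ can vanish on an interval only if $f\equiv0$.

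If $f\equiv0$, then every $f_n\equiv0$. After recentering, the densities $g_n$ converge weakly to the unit mass at $0$. So the measure $\sum c_y\delta_y$ is zero, a contradiction.

*Case 2: $\sum|\nu_j|<\infty$.* Translate $g$ so that its transform is $\prod(1+\nu_j\zeta)^{-1}$. Then $g_n$ itself converges weakly to the unit mass at $0$.

Suppose that $f$ vanishes near a point $t_0\notin Y$. Fix $j$ with $\nu_j>0$, and let $n\ge j$. Then $f_n=(1+\nu_jD)h$ for a bounded $h$ that vanishes near $t_0$. By (4),

$$0=\int_{-\infty}^{t_0}e^{x/\nu_j}f_n(x)\,dx=\int g_n(t)E(t)\,dt,\qquad E(t)=\sum_{y+t<t_0}c_y\,e^{(y+t)/\nu_j}.$$

The function $E$ is bounded, and it is continuous at $0$. Letting $n\to\infty$ gives $\sum_{y<t_0}c_ye^{y/\nu_j}=0$.

Now let $\nu_j\to0^+$. If some $y<t_0$ had $c_y\ne0$, the largest such $y$ would dominate the sum. Hence $c_y=0$ for all $y<t_0$. We may therefore take for $x_0$ any $y$ with $c_y\neq0$. $\square$

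**Proof of Theorem D.** Let $X$ and $Y$ be $\delta$-separated. Suppose that $f$ vanishes on $X$ and $c\ne0$. We may assume that $c$ is real. If $\gamma=0$, we may also assume, by reflection, that infinitely many $\nu_j$ are positive.

Take $n$ and $T$ from Lemma 3. If $\gamma=0$, take $x_0$ from Lemma 4 applied to $g_{n-1}$ and $f_{n-1}$. Otherwise put $x_0=0$.

Fix $u\in Y$ with $|c_u|\ge\frac12\|c\|_\infty$. For large $R$, choose $v\in Y\cap[R,\infty)$ with

$$|c_v|\ge\tfrac12\sup_{y\ge R}|c_y|.$$

If $Y\cap[R,\infty)$ is empty, adjoin $v=R+\delta$ to $Y$, with $c_v=0$. In both cases (6) holds. Put $r=\#(Y\cap[u,v])$.

The numbers $n,T,u,x_0$ do not depend on $R$. So for large $R$ the hypothesis provides points $t_1<\dots<t_{r+n}$ of $X$ in the interval

$$\big[\max(x_0,u+T+\delta),\ v-T-\delta\big].$$

By separation, any $x_1<\dots<x_r$ with $t_m\le x_m\le t_{m+n}$ satisfy (7).

If $\gamma>0$, then $n$ applications of Rolle's theorem and (4) give such zeros $x_m$ of $f_n$. By (F2), Proposition 2 applies to $g_n$ and gives $c=0$.

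If $\gamma=0$, then $n-1$ applications give zeros $x_1'<\dots<x'_{r+1}$ of $f_{n-1}$ with $t_m\le x_m'\le t_{m+n-1}$. By the choice of $x_0$, the function $f_{n-1}$ is not identically zero on $(x_m',x'_{m+1})$. So by (4), $f_n$ takes both signs on each of these $r$ intervals. For small $\tau$ the same is true of

$$f_n*\varphi_\tau=\sum_yc_y\,(g_n*\varphi_\tau)(\cdot-y),$$

which therefore has a zero $x_m$ in each of them. By (F2) and Lemma 3(a), Proposition 2 applies to $g_n*\varphi_\tau$ and gives $c=0$.

In both cases we have a contradiction. $\square$

For finite order we use the classical method of counting zeros of splines.

**Lemma 5.** *Let $N<\infty$, and let $X\succ Y$ be separated sets with*

$$\#(X\cap(a,b))\ge\#(Y\cap[a,b])-N\quad\text{for all }a<b.\tag{11}$$

*Then $A_{X,Y}$ is injective on $\ell^\infty(Y)$.*

*Proof.* Suppose that $c\neq0$ is real and $f|_X=0$. We have $\prod_{j\le N}(1+\nu_jD)f=\sum c_y\delta_y$, so $f\not\equiv0$. The functions $f_0=f,f_1,\dots,f_{N-2}$ are continuous. On each component of $\mathbb R\setminus Y$, the function $f$ is an exponential polynomial and $f_{N-1}$ is a multiple of $e^{-x/\nu_N}$. Thus $f_{N-1}$ has at most $\#(Y\cap(a,b))$ sign changes in $(a,b)$.

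Let $J$ be a connected component of $\operatorname{supp}f$. The zeros of $f$ in $J$ are isolated in $J$.

Suppose that $f$ has $z$ zeros in $[a,b]\subset J$. By (4), $f_1$ takes both signs between any two of them, so it has at least $z-1$ sign changes. By (4) again, each step from $f_k$ to $f_{k+1}$ with $1\le k\le N-2$ loses at most one sign change. Hence

$$z\le\#(Y\cap(a,b))+N-1.$$

Together with (2), this shows that $J$ is bounded. So $J=[a,b]$ with $a,b\in Y$, and $f$ vanishes on intervals adjacent to $J$.

It follows that $f_0,\dots,f_{N-2}$ vanish at $a$ and $b$. Put $z=\#(X\cap(a,b))$. Then $f$ has at least $z+2$ zeros in $J$, so $f_1$ has at least $z+1$ sign changes there. Because of the zeros at the endpoints, each further step now gains a sign change. Therefore

$$z+N-1\le\#(Y\cap(a,b))=\#(Y\cap[a,b])-2,$$

which contradicts (11). $\square$

## 5. Sampling and Gabor frames

**Proof of Theorem B.** *Sufficiency for $p=\infty$.* Fix $g,\delta,\varepsilon,C$, and also $\eta$ if $N<\infty$. Suppose there is no uniform lower bound. Then there are pairs $X_k,Y_k$ satisfying the hypotheses, and sequences $c^k$, with

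$$\|c^k\|_\infty=1,\qquad\|A_{X_k,Y_k}c^k\|_\infty\to0.$$

Translating both sets, we may assume that $0\in Y_k$ and $|c_0^k|\ge\frac12$.

Along a subsequence, the counting measures of $X_k$ and $Y_k$ and the measures $\sum c^k_y\delta_y$ converge vaguely. The limits correspond to $\delta$-separated sets $X,Y$ and a bounded sequence $c\ne0$. By the continuity and decay of $g$, we have $A_{X,Y}c=0$.

The limit sets satisfy (2) with $C+2$ in place of $C$. If $N<\infty$ they also satisfy (11): apply (3) to $X_k,Y_k$ and $[a-\eta/2,b+\eta/2]$, and pass to the limit. This contradicts Theorem D or Lemma 5.

Hence $A=A_{X,Y}$ satisfies $\|Ac\|_\infty\ge\alpha\|c\|_\infty$ with a uniform $\alpha>0$.

*Sufficiency for all $p$.* We use a standard exponential conjugation. By exponential decay there is $\theta>0$, depending only on $g,\delta,\alpha$, such that

$$\sup_x\sum_{y\in Y}g(x-y)\big(e^{\theta|x-y|}-1\big)\le\alpha/2.$$

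For $t\in Y$ let $\omega(x)=e^{-\theta|x-t|}$. Then $\|A(\omega c)-\omega Ac\|_\infty\le\frac\alpha2\|\omega c\|_\infty$, and so

$$|c_t|\le\|\omega c\|_\infty\le\frac2\alpha\|\omega Ac\|_\infty\le\frac2\alpha\sum_{x\in X}e^{-\theta|x-t|}\,|(Ac)(x)|.$$

Schur's test now gives the lower bound on every $\ell^p$.

*Necessity of (3).* Let $N<\infty$ and $\|Ac\|_p\ge\alpha\|c\|_p$. Suppose that (3) fails on $[a,b]$ for some $\eta<\delta$. Put

$$m=\#(Y\cap[a,b]),\qquad k=\#(X\cap[a+\eta,b-\eta]),$$

so that $k+N<m$. Then $\#(X\cap[a,b])\le k+2\le m$. By (2), $b-a\le C/\varepsilon$, and hence $m\le m_0:=1+C/(\varepsilon\delta)$.

The function $g$ is annihilated by $\prod_{\nu_j>0}(1+\nu_jD)$ on $(0,\infty)$, and by $\prod_{\nu_j<0}(1+\nu_jD)$ on $(-\infty,0)$. So for $c$ supported in $[a,b]$, the vanishing of $f$ outside $(a,b)$ imposes at most $N$ linear conditions.

Since $k+N<m$, there is such a $c$ with $\|c\|_p=1$ for which $f$ vanishes outside $(a,b)$ and on $X\cap[a+\eta,b-\eta]$. At most two points of $X$ remain, and at those points $|f|\le m_0\|g'\|_\infty\eta$. Thus $\alpha\le2m_0\|g'\|_\infty\eta$.

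Consequently (3) holds for all $\eta$ below a threshold that depends only on $g,\delta,\varepsilon,C,\alpha$. $\square$

**Proof of Theorem A.** By dilation we may assume $\beta=1$. Parseval's identity gives

$$\sum_{\lambda\in\Lambda}\sum_{m\in\mathbb Z}\big|\langle F,e^{2\pi im\,\cdot}g(\cdot-\lambda)\rangle\big|^2=\int_0^1\sum_{\lambda\in\Lambda}\Big|\sum_{k\in\mathbb Z}F(t+k)\,\check g(\lambda-t-k)\Big|^2dt.$$

The matrices on the right are uniformly bounded and norm-continuous in $t$. This yields the well-known criterion [GRS1, Theorem 2.3]:

> $(*)$ $\mathcal G(g,\Lambda\times\mathbb Z)$ is a frame if and only if the matrices $A_{\Lambda,\,t+\mathbb Z}$ formed with $\check g$ are bounded below on $\ell^2$, uniformly in $t$.

The condition $D^-(\Lambda)>1$ is necessary by (F4), so assume it. Then $\Lambda\succ t+\mathbb Z$ with constants independent of $t$, and the supremum in Theorem A is finite. The function $\check g$ is TP of order $N$. For $N=\infty$, Theorem B(a) completes the proof.

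Let $N<\infty$. By Theorem B(b) and the uniform threshold in its proof, the system is a frame if and only if (3) holds for $X=\Lambda$ and all $Y=t+\mathbb Z$ with a single small $\eta>0$.

An interval containing $j+N$ points of $t+\mathbb Z$ has length at least $j+N-1$. Conversely, every closed interval of that length contains $j+N$ such points for a suitable $t$. So the condition says that, for every $j\ge1$, each closed interval of length $j+N-1-2\eta$ contains at least $j$ points of $\Lambda$. Equivalently,

$$\lambda_{k+j}-\lambda_k\le j+N-1-2\eta\qquad\text{for all }k\in\mathbb Z,\ j\ge1.$$

This is the second condition of Theorem A. $\square$

## 6. Total positivity is necessary

**Proof of Theorem C.** The implication (ii)⇒(i) follows from Theorem B(a). Assume (i).

*Step 1: no nontrivial finite combination of translates of $g$ vanishes outside a bounded interval $I$.* Otherwise (i) fails for a finite $Y$ and $X=\mathbb Z\setminus I$. In particular, the translates of $g$ are linearly independent.

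*Step 2: a real combination $h=\sum_{j=1}^nc_j\,g(\cdot-y_j)$ has at most $n-1$ sign changes.* Suppose instead that $h$ strictly alternates in sign at $t_0<\dots<t_n$. For large $L$, put

$$H(x)=\sum_{k\in\mathbb Z}(-1)^{(n+1)k}\,h(x-kL).$$

Then $H(t_i)$ has the sign of $h(t_i)$, and $H(t_0+L)=(-1)^{n+1}H(t_0)$. So $H$ has $n+1$ distinct zeros in $(t_0,t_0+L)$.

Let $X$ be the $L$-periodic extension of these zeros, and let $Y=\{y_1,\dots,y_n\}+L\mathbb Z$. Then

$$D^-(X)=\frac{n+1}L>\frac nL=D^+(Y).$$

The coefficient sequence $d$ of $H$ satisfies $A_{X,Y}d=0$.

Put $d^R=d\,\mathbf 1_{[-R,R]}$. Then $\|d^R\|_2^2\asymp R$ and $\|A_{X,Y}d^R\|_\infty=O(1)$. Since $A_{X,Y}d=0$, the norm $\|A_{X,Y}d^R\|_1$ is at most $\|d\|_\infty\sum|g(x-y)|$, where the sum is over pairs with exactly one of $x,y$ in $[-R,R]$. Hence

$$\|A_{X,Y}d^R\|_1\lesssim\sum_k\min(|k|+1,R)\max_{[k,k+1]}|g|=o(R).$$

So $\|A_{X,Y}d^R\|_2^2=o(R)$, contradicting (i).

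*Step 3: total positivity.* Changing the sign of $g$ if necessary, choose $x_0$ with $g(x_0)>0$. Suppose that $\det(g(x_i-y_j))<0$ for some increasing $n$-tuples. For $x_i=x_0+iL$ and $y_j=jL$ with $L$ large, the determinant is positive. Both signs persist for $g*\varphi_\tau$ when $\tau$ is small.

The set of pairs of increasing $n$-tuples is connected, so some such determinant of $g*\varphi_\tau$ vanishes. Thus there is a nontrivial real combination $h$ of $n$ translates of $g$ such that $h*\varphi_\tau$ has $n$ distinct zeros. By Step 1, $h\not\equiv0$. By (F3), $h$ has at least $n$ sign changes, contradicting Step 2. Hence $g$ is TP.

If its order $N$ were finite, the dimension count in Section 5 would give a compactly supported nontrivial combination of $N+1$ translates. This contradicts Step 1. $\square$

## 7. Proof of Theorem E

### (a) The Poisson kernel

By dilation, which changes only $w$, we may assume $\beta=1$. The criterion $(*)$ holds for this $g$ with the same proof.

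Let $f=\sum_kc_k\,g(\cdot-k)$ with $c\in\ell^2$. Since $\hat g$ has no zeros, $\|f\|_2\asymp\|c\|_2$. The $1$-periodic function $B(x)=\cosh2\pi w-\cos2\pi x$ satisfies $B\asymp1$ on $\mathbb R$ and vanishes at $\pm iw$. So $Bg$ is entire of exponential type $2\pi$, and $Bf=\sum c_k(Bg)(\cdot-k)$ has spectrum in $[-1,1]$.

By Beurling's classical theorem (see [GRS1, Theorem 1.1]), every separated set with $D^->2$ is sampling for $L^2$ functions with this spectrum. The constants are invariant under translation, so $(*)$ gives a frame.

For sharpness, let

$$S(x)=\sum_kg(x-k)=\frac{\pi\sinh2\pi w}{w\,B(x)}.$$

Take $c_k=k^{-2}$ for $k\ne0$, and choose $c_0$ so that $\sum c_k=-S(1/4)$. Split the sum $x^2f(x)=\sum_kc_k\,x^2g(x-k)$ into two parts and let $|x|\to\infty$.

- For $|k|\le|x|/2$ we have $x^2g(x-k)\le4$, and $x^2g(x-k)\to1$ for each fixed $k$. So this part tends to $\sum c_k$.
- For $|k|>|x|/2$ we have $x^2/k^2\le4$, and $x^2/k^2\to1$ uniformly for $|x-k|\le|x|^{1/2}$. So this part is $S(x)+o(1)$.

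Therefore

$$x^2f(x)=S(x)-S(1/4)+o(1).$$

The function $S-S(1/4)$ changes sign at every point of $\frac14+\frac12\mathbb Z$. So $f$ has zeros $\lambda_j=\frac14+\frac j2+o(1)$ for all large $|j|$. They form a separated set $\Lambda$ with $D^\pm(\Lambda)=2$, and $A_{\Lambda,\mathbb Z}c=0$. By $(*)$ the system is not a frame. $\square$

### (b) Hyperbolic secants

Necessity follows from (F4). The upper frame bound holds because $g$ is a Schwartz function and the sets are separated. For the lower bound we transfer the problem to the Gaussian. Related links between secants and Gaussians appear in [JS, BB].

After a dilation, $g(t)=e^{bt}/(1+e^t)$ with $0<b<1$. Let $\Lambda$ be $\delta$-separated. Choose $\alpha$ with $D^-(\Lambda)>1/\alpha$ and $D^-(M)>\alpha$, and put $\psi(t)=e^{-t^2/(2\alpha)}$. By Theorem A and the Fourier transform, $\mathcal G(\psi,\alpha\mathbb Z\times M)$ is a frame.

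*Step 1: a balanced subset.* For $\Gamma\subset\Lambda$, let $n(t)=\#(\Gamma\cap(0,t])$ for $t\ge0$ and $n(t)=-\#(\Gamma\cap(t,0])$ for $t<0$. We construct $\Gamma$ so that

$$E(t)=\int_0^t\big(n(s)-s/\alpha-b\big)\,ds\quad\text{is bounded on }\mathbb R.\tag{12}$$

Choose an integer $q\ge2$ such that each half-open interval of length $L=\alpha q$ contains at least $q+1$ points of $\Lambda$. Put $K=q+3$ and $e_j=n(jL)-jq$.

For $j=0,1,\dots$ in turn, select $q-1$, $q$ or $q+1$ points from $(jL,(j+1)L]$ so that

$$e_{j+1}=\begin{cases}\min(e_j+1,K)&\text{if }E(jL)\le0,\\ \max(e_j-1,-K)&\text{if }E(jL)>0.\end{cases}$$

On this block the integrand in (12) differs from $e_j$ by at most $q+2$. So it is bounded, it is positive if $e_j=K$, and it is negative if $e_j=-K$.

During any run of indices with $E(jL)\le0$, we reach $e_j=K$ within $2K$ steps, and $E$ then increases for the rest of the run. Hence $E$ is bounded below on $[0,\infty)$. In the same way it is bounded above. The negative half-line is treated by the reflected construction, with $-b$ in place of $b$.

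*Step 2: partial fractions.* Put

$$\Theta(z)=\prod_{\lambda\in\Gamma,\ \lambda>0}(1+e^{z-\lambda})\prod_{\lambda\in\Gamma,\ \lambda\le0}(1+e^{\lambda-z}),\qquad W(t)=e^{t^2/(2\alpha)+bt}.$$

For real $t$,

$$\log\Theta(t)=\int_0^tn(s)\,ds+\sum_{\lambda\in\Gamma}\log\big(1+e^{-|t-\lambda|}\big).$$

So $\Theta\asymp W$ on $\mathbb R$, by (12) and separation. The same factorization gives $|\Theta(z)|\asymp W(\operatorname{Re}z)$ when $\operatorname{dist}(\operatorname{Re}z,\Gamma)\ge\delta/2$, and $|\Theta'(\lambda+i\pi)|\asymp W(\lambda)$ for $\lambda\in\Gamma$.

For $k\in\mathbb Z$, regard $e^{kz}/\Theta(z)$ as a meromorphic function of $e^z\in\mathbb C\setminus\{0\}$. It has simple poles at the points $-e^\lambda$. It tends to zero uniformly on suitable circles whose radii tend to $0$ and to $\infty$. The residue theorem gives

$$\frac{e^{kt}}{\Theta(t)}=\sum_{\lambda\in\Gamma}\frac{(-1)^{k+1}e^{k\lambda}}{\Theta'(\lambda+i\pi)}\cdot\frac1{1+e^{t-\lambda}}.$$

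Multiply by $e^{bt-\alpha k^2/2}$ and put $m=W/\Theta\asymp1$. We obtain

$$m(t)\,\psi(t-\alpha k)=\sum_{\lambda\in\Gamma}a_{k\lambda}\,g(t-\lambda),\qquad|a_{k\lambda}|\asymp\psi(\lambda-\alpha k).$$

By Schur's test, the matrix $(a_{k\lambda})$ is bounded on $\ell^2$. Hence for every $F\in L^2(\mathbb R)$,

$$\|F\|_2^2\asymp\|mF\|_2^2\lesssim\sum_{\mu\in M}\sum_{k\in\mathbb Z}\big|\langle F,e^{2\pi i\mu\,\cdot}\,m\,\psi(\cdot-\alpha k)\rangle\big|^2\lesssim\sum_{\mu\in M}\sum_{\lambda\in\Gamma}\big|\langle F,e^{2\pi i\mu\,\cdot}g(\cdot-\lambda)\rangle\big|^2.$$

Since $\Gamma\subset\Lambda$, this is the lower frame bound. $\square$
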